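\documentclass[11pt]{article}
\title{Cocycle superrigidity and orbit equivalence invariance of entropy for groups of cost one.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\def\cA{{\mathcal{A}}}
\def\cE{{\mathcal{E}}}
\def\cF{{\mathcal{F}}}
\def\ZZ{{\mathbb{Z}}}
\def\EE{{\mathbb{E}}}
\def\PP{{\mathbb{P}}}
\def\one{{\mathbf{1}}}
\def\rv{{\mathbf{v}}}
\def\Rok{{h^{\mathrm{Rok}}}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ent}{Ent}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\maketitle

\begin{abstract}
Popa proved cocycle superrigidity for Bernoulli shifts of Kazhdan groups and of nonamenable products. We prove a rigidity theorem for \emph{all} free ergodic actions of nonamenable groups of fixed price one: every cocycle into a residually finite group descends, up to cohomology, to a factor of arbitrarily small entropy. It follows that Rokhlin entropy is an orbit equivalence invariant for residually finite nonamenable groups of fixed price one, with no integrability assumption. We also show that Bernoulli shifts are cocycle superrigid for residually finite targets whenever the acting group is nonamenable and has sofic actions of cost arbitrarily close to one.
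\end{abstract}

\section{Introduction.}
\label{section:intro}

Let $G$ and $H$ be countable groups. Extending work of Chung and Jiang \cite{cj}, Cohen \cite{cohen} showed that a single connectivity property of a finitely generated group $G$, one endedness, forces all continuous $H$-valued cocycles over its full shifts to come from homomorphisms. We study the measurable problem on which this result is modeled. The connectivity property we use is \emph{cost one}, which says that orbits can be connected using barely more than one edge per point. Throughout, an action is a measure preserving action on a standard probability space. A Bernoulli shift is the shift action on a product probability space $K^G$.

\begin{definition}
Given an action of $G$ on $(X,\mu)$, a cocycle is a measurable map $c:G\times X\to H$ satisfying $c(gh,x)=c(g,hx)c(h,x)$ almost everywhere. It is cohomologous to the cocycle $c'$, with transfer function $b:X\to H$, if $b$ is measurable and $c(g,x)=b(gx)c'(g,x)b(x)^{-1}$ almost everywhere.
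\end{definition}

A group has \emph{fixed price one} if all of its free actions have cost one (Definition \ref{definition:cost}). Our first theorem assumes no mixing or malleability of the action, and no integrability of the cocycle.

\begin{theorem}
\label{theorem:smallintro}
Let $G$ be a nonamenable group of fixed price one acting freely and ergodically on $X$, let $H$ be residually finite, and let $c:G\times X\to H$ be a cocycle. For every $\epsilon>0$ there is a countable partition of $X$, of Shannon entropy less than $\epsilon$, such that $c$ is cohomologous to a cocycle which is measurable with respect to the factor generated by this partition.
\end{theorem}

The \emph{Rokhlin entropy} $\Rok(G,X)$ of an ergodic action is the infimum of the Shannon entropies of its countable generating partitions. It is the Kolmogorov--Sinai entropy for free actions of amenable groups \cite{std}. For a Bernoulli shift of a sofic group with a base of finite entropy, it is the entropy of the base \cite{bowensofic}.

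\begin{theorem}
\label{theorem:entropyintro}
Let $G$ and $H$ be residually finite, nonamenable groups of fixed price one. If free ergodic actions of $G$ on $X$ and of $H$ on $Y$ are orbit equivalent, then
$$\Rok(G,X)=\Rok(H,Y).$$
\end{theorem}

See Theorems \ref{theorem:small} and \ref{theorem:entropy} for the proofs. The latter also treats stable orbit equivalence. Groups of fixed price one include groups with an infinite amenable normal subgroup and right-angled Artin groups with connected defining graph \cite{gaboriau}, inner amenable groups \cite{td}, and all products of two infinite groups \cite{khezeli}. Thus Theorem \ref{theorem:entropyintro} applies to every free ergodic action of $F_2\times\ZZ$, of $\mathrm{SL}_2(\ZZ)\ltimes\ZZ^2$, of $(\ZZ/2\ZZ)\wr F_2$, or of a nonamenable product of two infinite residually finite groups. Its conclusion is false for infinite amenable groups, all of whose free ergodic actions are orbit equivalent \cite{ow}. It is also false for free groups, whose Bernoulli shifts are orbit equivalent regardless of their entropy \cite{bowenoe}.

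For Bernoulli shifts we can remove the small factor altogether. Here we need cheap actions only of a certain kind. Say that $G$ is \emph{sofically cheap} if it has free ergodic sofic actions (Definition \ref{definition:sofic}) of cost arbitrarily close to one.

\begin{theorem}
\label{theorem:bernoulliintro}
If $G$ is nonamenable and sofically cheap, and $H$ is residually finite, then every cocycle $c:G\times K^G\to H$ over a Bernoulli shift is cohomologous to a homomorphism. In particular, this holds when $G$ is nonamenable and is one of the following.
\begin{itemize}
\item[(a)] A sofic group of fixed price one.
\item[(b)] A finitely generated residually finite group with $\inf d(G_0)/[G:G_0]=0$, where $G_0$ ranges over the subgroups of finite index and $d$ denotes the least number of generators.
\item[(c)] A finitely generated, virtually RFRS group with vanishing first $\ell^2$-Betti number.
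\end{itemize}
\end{theorem}

See Theorem \ref{theorem:bernoulli} for the proof, and Corollary \ref{corollary:oe} for the resulting orbit equivalence rigidity. Class (b) contains every $N\rtimes\ZZ$ with $N$ finitely generated and residually finite, such as the groups $F_r\rtimes\ZZ$. In (c), RFRS stands for residually finite rationally solvable. A group which virtually embeds in a right-angled Artin group is virtually RFRS \cite{agol}.

\paragraph{Earlier work on entropy.} Rudolph and Weiss \cite{rw} showed that an orbit equivalence between amenable group actions preserves entropy relative to any factor over which its cocycle is defined. Austin \cite{austin} introduced the strategy of moving a cocycle to a factor of small entropy by means of a sparse connected subgraph, and carried it out for integrable cocycles of amenable groups. Kerr and Li \cite{kl1,kl2} proved invariance of maximal sofic entropy for large classes of groups, assuming that the cocycles are bounded or have finite Shannon entropy. Gaboriau and Seward \cite{gs} used cost to bound the growth of entropy under finite-to-one factor maps, and Lemma \ref{lemma:coding} is in the same spirit. For unrestricted orbit equivalences, apart from groups whose orbit equivalences can be described explicitly (see \cite{furmansurvey}), the closest result we know is due to Bowen and Tucker-Drob \cite{btd}. They showed that, for groups with cocycle superrigid Bernoulli shifts, the \emph{weak Pinsker entropy} is an orbit equivalence invariant. That invariant measures Bernoulli direct factors, and their theorem leaves open the invariance of Rokhlin entropy.

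\paragraph{Earlier work on superrigidity.} Cocycle superrigidity of Bernoulli shifts is due to Popa for Kazhdan groups \cite{popa1} and nonamenable products \cite{popa2}. It was extended to groups with $L^2$-rigid von Neumann algebra \cite{ps}, to nonamenable inner amenable groups \cite{td}, and to nonamenable lattices in products \cite{btd}. It has been conjectured that the right hypothesis on a nonamenable group is the vanishing of its first $\ell^2$-Betti number; see \cite{ps} and \cite[Problem IV]{ioana}. Those theorems allow arbitrary countable targets. Ours do not: residual finiteness of $H$ is used in an essential way, and we do not know whether it can be dropped. Thus Theorem \ref{theorem:bernoulliintro} does not settle the conjecture. It gives the predicted superrigidity, for residually finite targets, from a hypothesis which involves neither Kazhdan subgroups nor commuting subgroups.

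\subsection{Outline}
In \S\ref{section:geometry} we recall cost and draw two consequences of nonamenability. The more important, Lemma \ref{lemma:sparse}, finds infinite connected sets of tiny measure on which a given cocycle is bounded. In \S\ref{section:entropy} we prove three lemmas about partitions of small entropy. In \S\ref{section:cocycles} we explain how to record a cocycle in a factor, and we recall Popa's criterion for untwisting a cocycle over a Bernoulli shift.

\paragraph{Proof strategy.} The proofs in \S\ref{section:main} proceed as follows.
\begin{itemize}
\item Record $c$ along the edges of a sparse graph with infinite components on which it is bounded. This takes little entropy.
\item For each finite quotient of $H$, join these components by a very cheap graphing, and record only the image of $c$ in that quotient along the new edges. The entropies can be made summable, and the images together determine $c$ (Proposition \ref{proposition:legible}).
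\item Use this record to carry a generating partition across an orbit equivalence (Theorem \ref{theorem:entropy}).
\item Over a Bernoulli shift, with $H$ finite, resample a few coordinates while holding the record fixed. A spectral gap shows that $c(g,\cdot)$ changes little, uniformly in $g$. Since the record has small entropy, the same is true without holding it fixed (Proposition \ref{proposition:finite}).
\item Pass from finite to residually finite $H$ by a continuity argument (Theorem \ref{theorem:bernoulli}).
\end{itemize}

\section{Geometry of orbits.}
\label{section:geometry}

\paragraph{Notation, assumptions, and conventions.} From now on $G$ is nonamenable, and null sets are ignored. A \emph{factor} is an invariant sub-$\sigma$-algebra, which we identify with the corresponding quotient action. For a function $f$ on a $G$-space, put $f_g(x):=f(gx)$ and $f_F:=(f_g)_{g\in F}$. The shift on $K^G$ is $(gx)(h)=x(g^{-1}h)$, and we index coordinates by $x_g:=x(g^{-1})$, so that $(hx)_g=x_{gh}$. We will use the fact that a Borel graph of bounded degree has a proper Borel coloring with finitely many colors and a Borel maximal independent set \cite{kst}.

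By Kesten's criterion, after taking a convolution power, there is a symmetric, finitely supported probability measure $m$ on $G$ such that convolution by $m$ has norm at most $1/8$ on $\ell^2(G)$. We fix such an $m$, and let $S$ be its support.

\begin{lemma}
\label{lemma:poincare}
Let $G$ act on $X$, and let $f\in L^2(X)$ be real. If $\sum_g\langle f_g,f\rangle^2<\infty$, then
$$\|f\|^2\leq\sum_{s}m(s)\|f_s-f\|^2.$$
The same inequality holds for every real $f\in L^2$ of mean zero on a Bernoulli shift.
\end{lemma}

\begin{proof}
Put $\varphi(g):=\langle f_g,f\rangle$, and let $P$ be the self-adjoint operator $f\mapsto\sum_s m(s)f_s$. Then
$$\langle P^{2n}f,f\rangle=\sum_g m^{*2n}(g)\varphi(g)\leq 8^{-2n}\|\varphi\|_{\ell^2}$$
for all $n$. Hence the spectral measure of $f$ is supported in $[-1/8,1/8]$, and
$$\sum_s m(s)\|f_s-f\|^2=2\langle(1-P)f,f\rangle\geq\tfrac74\|f\|^2.$$
On a Bernoulli shift, $\varphi$ is finitely supported when $f$ has mean zero and depends on finitely many coordinates. The last assertion follows by density.
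\end{proof}

\begin{definition}
\label{definition:cost}
Let $G$ act freely on $(Z,\mu)$, and let $B\subseteq Z$ be measurable. A graphing of $B$ is a family of measurable sets $D_g\subseteq B\cap g^{-1}B$, for $g\in G$, such that any two points of $B$ in the same orbit are joined by a path made of edges $\{z,gz\}$ with $z\in D_g$. Its size is $\sum_g\mu(D_g)$. The cost of the action is the infimum of the sizes of the graphings of $Z$.
\end{definition}

We will use Gaboriau's induction formula \cite{gaboriau}: if the action is ergodic, has cost $C$, and $\mu(B)>0$, then the infimum of the sizes of the graphings of $B$ is
\begin{equation}
\label{equation:induction}
C-1+\mu(B).
\end{equation}

Given a cocycle $c:G\times X\to H$, a symmetric set $A\subseteq H$, and $U\subseteq X$, let $\Gamma_A(U)$ denote the graph with vertex set $U$ whose edges are the pairs $\{x,sx\}\subseteq U$ with $s\in S$ and $c(s,x)\in A$. This condition is symmetric because $c(s^{-1},sx)=c(s,x)^{-1}$. The next lemma is where the proof of Theorem \ref{theorem:smallintro} uses nonamenability. Linking sparser and sparser nets, as we do in its proof, is a familiar device; compare \cite{austin,cgmt}.

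\begin{lemma}
\label{lemma:sparse}
Let $G$ act freely on $(X,\mu)$, and let $c:G\times X\to H$ be a cocycle. There is a finite symmetric set $A\subseteq H$ with the following property. For every $\eta>0$ there is a set $U$ with $0<\mu(U)<\eta$ such that all components of $\Gamma_A(U)$ are infinite.
\end{lemma}

\begin{proof}
For $Y\subseteq X$, put
$$\deg_Y(x):=m\{s:sx\in Y,\ c(s,x)\in A\},\qquad e(Y):=\int_Y\deg_Y\,d\mu.$$
Choose $A$ so large that $e(X)\geq3/4$. Starting with $Y_0:=X$, obtain $Y_{n+1}$ from $Y_n$ by deleting the set $D_n:=\{x\in Y_n:\deg_{Y_n}(x)<1/4\}$. Symmetry of $m$ and invariance of $\mu$ give
$$e(Y_n)-e(Y_{n+1})\leq2\int_{D_n}\deg_{Y_n}\,d\mu\leq\mu(D_n)/2.$$
The $D_n$ are disjoint, so $Y:=\bigcap_nY_n$ has $e(Y)\geq1/4$. In particular $\mu(Y)>0$. As $S$ is finite, $\deg_Y\geq1/4$ on $Y$.

Let $B$ be a finite subset of a component of $\Gamma_A(Y)$, and let $B^+$ be its $1$-neighborhood in this graph. Identifying the orbit with $G$, we get
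$$\tfrac14|B|\leq\sum_{x\in B}\sum_s m(s)\one_{B^+}(sx)\leq\tfrac18|B|^{1/2}|B^+|^{1/2}.$$
Thus $|B^+|\geq4|B|$, and every ball of radius $j$ in $\Gamma_A(Y)$ has at least $4^j$ points.

Let $N_j\subseteq Y$ be a maximal Borel set whose points are at pairwise distances greater than $2j$ in $\Gamma_A(Y)$. The $j$-balls about its points are disjoint, so $\mu(N_j)\leq4^{-j}$. The $2j$-balls about its points cover $Y$, so $\mu(N_j)>0$. Join each point of $N_j$ to a point of $N_{j+1}$ by a measurably chosen path with at most $2j+3$ vertices. Let $U$ consist of the vertices of all these paths for $j\geq n$. If $n$ is large, then
$$0<\mu(U)\leq\sum_{j\geq n}(2j+3)4^{-j}<\eta.$$
Each component of $\Gamma_A(U)$ meets $N_j$ for all large $j$. By the Borel--Cantelli lemma, almost every orbit has no point belonging to infinitely many $N_j$. The components are therefore infinite.
\end{proof}

\section{Partitions of small entropy.}
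\label{section:entropy}

We represent countable partitions by \emph{observables}, that is, measurable functions with countable range. Write $\Ent$ for Shannon entropy, $I$ for mutual information, and $\gen{\alpha}$ for the factor generated by the translates $\alpha_g$ of an observable $\alpha$. If $\alpha$ takes a blank value $*$ outside a set of measure at most $p\leq1/2$, and takes at most $q$ other values, then
\begin{equation}
\label{equation:sparse}
\Ent(\alpha)\leq\mathsf{e}(p,q):=-p\log p-(1-p)\log(1-p)+p\log q.
\end{equation}
For fixed $q$, this tends to $0$ with $p$. A sequence of observables with summable entropies is, almost everywhere, a single observable whose entropy is at most the sum. Recall Pinsker's inequality: the square of the total variation distance between two probability measures is at most half their relative entropy.

The first lemma is due to Seward and Tucker-Drob \cite{std}. We include a short proof.

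\begin{lemma}
\label{lemma:free}
If $G$ acts freely on $X$ and $\epsilon>0$, there is an observable $\gamma$ with $\Ent(\gamma)<\epsilon$ such that the factor $\gen{\gamma}$ is free.
\end{lemma}

\begin{proof}
Fix $g\neq1_G$, a small $p>0$, and $n\geq1$. Choose $F\subseteq G$ with $|F|=n$ and $F\cap Fg=\emptyset$. There is a finite measurable coloring of $X$ such that, for each $x$, the points $hx$ with $h\in F\cup Fg$ have distinct colors. Form a random set $D$ by including each color class independently with probability $p$. For each $x$, the probability that $\one_D(hx)=\one_D(hgx)$ for all $h\in F$ is $(1-2p(1-p))^n$. By Markov's inequality, there is a $D$ with $\mu(D)\leq3p$ for which the set of such $x$ has measure at most $3(1-2p(1-p))^n$.

Hence, for each $g\neq1_G$ and $j\geq1$, we can choose a set $D_{g,j}$ of arbitrarily small measure whose translates distinguish $x$ from $gx$ outside a set of measure $1/j$. Make the entropies of the indicators of these sets sum to less than $\epsilon$, and let $\gamma$ be the family of these indicators.
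\end{proof}

The rest of this section is needed only for Theorem \ref{theorem:bernoulliintro}.

\begin{definition}
\label{definition:sofic}
A free action of $G$ on $Z$ is sofic if, for every finite-valued observable $\gamma:Z\to C$, every finite $E\subseteq G$ and every $\eta>0$, there are a finite nonempty set $V$ and maps $\sigma:G\to\mathrm{Sym}(V)$ and $z:V\to C$ with the following properties.
\begin{itemize}
\item All but at most $\eta|V|$ points $v$ are good. This means that the points $\sigma(g)v$ for $g\in E$ are distinct, and that $\sigma(g)\sigma(h)v=\sigma(gh)v$ for $g,h\in E$.
\item For $\rv$ uniform in $V$, the law of $(z(\sigma(g)\rv))_{g\in E}$ is within $\eta$ of the law of $\gamma_E$ in total variation.
\end{itemize}
\end{definition}

There are two standard examples. The Bernoulli shift $[0,1]^G$ of a sofic group is sofic, as one sees by labeling a sofic approximation at random. The action on $\varprojlim G/G_n$ is sofic for any chain of finite index normal subgroups with trivial intersection, as one sees by taking $V=G/G_n$.

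The next lemma says that a factor of small entropy reveals little about any fixed set of Bernoulli coordinates. It is a form of the counting argument underlying sofic entropy \cite{bowensofic}.

\begin{lemma}
\label{lemma:sofic}
Let $Z$ be a sofic action, let $L^G$ and $K^G$ be Bernoulli shifts, and let $\cE$ be the factor $Z\times L^G$ of $\Omega:=Z\times L^G\times K^G$. Let $\beta$ be a finite-valued function of the identity coordinate of $K^G$. For every finite-valued observable $\alpha$ on $\Omega$ and every finite $F\subseteq G$,
$$I(\beta_F;\cE\vee\gen{\alpha})\leq|F|\Ent(\alpha).$$
\end{lemma}

\begin{proof}
By martingale convergence, it suffices to bound $I(\beta_F;e,\alpha_{F'})$, where $e$ is a finite-valued $\cE$-measurable observable and $F'\subseteq G$ is finite. This quantity and $\Ent(\alpha)$ change little if $e$ and $\alpha$ are modified on sets of small measure, keeping their ranges fixed. Write $w$ and $y$ for the coordinates in $L^G$ and $K^G$. We may thus assume that
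$$\alpha=\hat\alpha\big((\gamma_g,w_g,y_g)_{g\in E_0}\big),\qquad e=\hat e\big((\gamma_g,w_g)_{g\in E_0}\big),$$
where $\gamma$ is a finite-valued observable on $Z$ and $E_0\supseteq F\cup F'\cup\{1_G\}$ is finite.

Take $V,\sigma,z$ as in Definition \ref{definition:sofic} for $\gamma$, $E:=E_0E_0$ and $\eta$. Give the points $v\in V$ independent random labels $w(v)\in L$ and $y(v)\in K$. Let $\beta(v):=\beta(y(v))$, and define $\alpha(v)$ and $e(v)$ by applying $\hat\alpha$ and $\hat e$ to the labels of the points $\sigma(g)v$, for $g\in E_0$. Put
$$B(v):=(\beta(\sigma(g)v))_{g\in F},\qquad R(v):=\big(e(v),(\alpha(\sigma(g)v))_{g\in F'}\big).$$
Let $\rv$ be uniform in $V$ and independent of the labels. The law of $(B(\rv),R(\rv),\alpha(\rv))$ is within $2\eta$ of that of $(\beta_F,(e,\alpha_{F'}),\alpha)$.

Let $Y$ be the whole array $(w(v),\alpha(v))_{v\in V}$. Order $V$, and set $i_v:=I\big(\beta(v);Y,(\beta(v'))_{v'<v}\big)$. The $\beta(v)$ are independent of each other and of the $w$-labels. So the chain rule gives
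$$I\big((\beta(v))_{v\in J};Y\big)\leq\sum_{v\in J}i_v\qquad\text{for every }J\subseteq V,$$
and, together with concavity of entropy, it gives
$$\sum_{v\in V}i_v=I\big((\beta(v))_{v\in V};Y\big)\leq\sum_{v\in V}\Ent(\alpha(v))\leq|V|\Ent(\alpha(\rv)).$$
Each point of $V$ lies in $\sigma(F)v$ for at most $|F|$ values of $v$. Therefore $I(B(\rv);Y\mid\rv)\leq|F|\Ent(\alpha(\rv))$. Also $\Ent(B(\rv))\leq|F|\Ent(\beta)$, while $\Ent(B(v))=|F|\Ent(\beta)$ for good $v$, so $I(B(\rv);\rv)\leq\eta|F|\Ent(\beta)$. Since $R(\rv)$ is a function of $(\rv,Y)$, we conclude that
$$I(B(\rv);R(\rv))\leq\eta|F|\Ent(\beta)+|F|\Ent(\alpha(\rv)).$$
Now let $\eta\to0$.
\end{proof}

Our last lemma says that revealing an observable at a sparse random set of places makes its correlations summable. It is an infinite version of Montanari's pinning lemma \cite{montanari}. It plays the role of the spectral gap over Pinsker factors found by Hayes \cite{hayes} and Seward \cite{sewardkoopman}.

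\begin{lemma}
\label{lemma:pinning}
Let $\cF$ be a factor of an action on $\Omega_0$, and let $b$ be a finite-valued observable on $\Omega_0$. Write $u$ for the second coordinate of $\Omega_0\times[0,1]^G$. Let $\pi^p$ equal $b$ where $u_{1_G}\leq p$, and $*$ elsewhere, and let $\cA_p$ be the factor generated by $\cF$, $u$ and $\pi^p$. Then, for almost every $p\in(0,1)$,
$$\sum_{g\in G}I(b;b_g\mid\cA_p)<\infty.$$
\end{lemma}

\begin{proof}
For $J\subseteq G$, let $\Phi(J):=\Ent(b\mid\cF,b_J)$. This is a bounded nonincreasing function of $J$, and it is Borel by martingale convergence. Put $J_p:=\{g\neq1_G:u_g\leq p\}$ and $\psi(p):=\EE\,\Phi(J_p)$. Conditioning on $u$, we find for $g\neq1_G$ that
$$I(b;b_g\mid\cA_p)\leq\Delta_g(p):=\EE\big[\Phi(J_p\setminus\{g\})-\Phi(J_p\cup\{g\})\big].$$
Indeed, given $u$, the mutual information vanishes if $b$ or $b_g$ is revealed, and otherwise equals the expression in brackets.

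Since $\psi$ is monotone, it is differentiable almost everywhere. Let $p$ be a point of differentiability, let $F\subseteq G\setminus\{1_G\}$ be finite, and put
$$\psi_F(r):=\EE\,\Phi\big((J_p\setminus F)\cup(J_r\cap F)\big).$$
This is a polynomial in $r$, with $\psi_F(p)=\psi(p)$ and $\psi_F'(p)=-\sum_{g\in F}\Delta_g(p)$. For $r\geq p$ we have $\psi_F(r)\geq\psi(r)$. Thus $\sum_{g\in F}\Delta_g(p)\leq-\psi'(p)$, and this bound does not depend on $F$.
\end{proof}

\section{Cocycles and factors.}
\label{section:cocycles}

In this section $c:G\times\Omega\to H$ is a cocycle over an action on $(\Omega,\mu)$. We call it \emph{$\cF$-measurable} if each function $c(g,\cdot)$ is.

\begin{definition}
\label{definition:legible}
Let $\cF$ be a factor and $U\in\cF$. We say that $c$ is $\cF$-legible on $U$ if
$$\{x\in U\cap g^{-1}U:c(g,x)=h\}\in\cF\qquad\text{for all }g\in G,\ h\in H.$$
\end{definition}

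\begin{lemma}
\label{lemma:transfer}
If $c$ is $\cF$-legible on a set $U$ which meets almost every orbit, then $c$ is cohomologous to an $\cF$-measurable cocycle.
\end{lemma}

\begin{proof}
Enumerate $G$, and let $a(x)$ be the first element with $a(x)x\in U$. The function $a$ is $\cF$-measurable. Setting $b(x):=c(a(x),x)^{-1}$, we have
$$b(gx)^{-1}c(g,x)b(x)=c\big(a(gx)\,g\,a(x)^{-1},\,a(x)x\big).$$
The right side is the value of $c$ between two points of $U$, so it is $\cF$-measurable.
\end{proof}

\begin{lemma}
\label{lemma:coding}
Suppose that $H$ is finite and $0<\eta<1/4$. Let $\cF$ be a free ergodic factor of cost less than $1+\eta$, and let $B\in\cF$ with $0<\mu(B)\leq\eta$. Then there is a finite-valued observable $\alpha$ with $\Ent(\alpha)\leq\mathsf{e}(2\eta,|H|)$ such that $c$ is $(\cF\vee\gen{\alpha})$-legible on $B$.
\end{lemma}

\begin{proof}
By (\ref{equation:induction}), applied in the factor, $B$ has a graphing by sets $D_g\in\cF$ with $\sum_g\mu(D_g)<2\eta$. The factor is nonatomic, so there are disjoint sets $E_g\in\cF$ with $\mu(E_g)=\mu(D_g)$. It is ergodic, so there are partitions $D_g=\bigsqcup_{a\in G}D_{g,a}$ into sets of $\cF$ such that $E_g=\bigsqcup_a aD_{g,a}$. Define
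$$\alpha(ax):=c(g,x)\qquad\text{for }x\in D_{g,a},$$
and let $\alpha=*$ outside $\bigcup_gE_g$. The entropy bound follows from (\ref{equation:sparse}).

The restriction of $c(g,\cdot)$ to $D_g$ is now $(\cF\vee\gen{\alpha})$-measurable. If $x,gx\in B$, then their images in the factor are joined by a path in the graphing, which may be chosen $\cF$-measurably. Since the factor is free, the product of the group elements along this path is $g$. The cocycle identity then expresses $c(g,x)$ as a product of recorded values and their inverses.
\end{proof}

For a factor $\cA$, let $\lambda_\cA$ denote the relatively independent self-joining of $\mu$ over $\cA$. This is the law of a pair $(x,x')$ of conditionally independent samples given $\cA$. Define
\begin{equation}
\label{equation:collision}
p_\cA(g):=\lambda_\cA\{c(g,x)=c(g,x')\}=\sum_{h\in H}\big\|\EE[\one_{\{c(g,\cdot)=h\}}\mid\cA]\big\|_2^2.
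\end{equation}
The second expression shows that $p_\cA(g)$ increases with $\cA$.

\begin{lemma}
\label{lemma:uniform}
Suppose that $H$ is finite, and that $c$ is cohomologous to an $\cA$-measurable cocycle with a transfer function $b$ satisfying $\sum_gI(b;b_g\mid\cA)<\infty$. Then, for all $g\in G$,
$$1-p_\cA(g)\leq2|H|\sum_s m(s)(1-p_\cA(s)).$$
\end{lemma}

\begin{proof}
Work on $(\Omega\times\Omega,\lambda_\cA)$, and let $D:=\{b(x)=b(x')\}$. The $\cA$-measurable cocycle has the same values at $x$ and $x'$. Hence any two of the three events
\begin{equation}
\label{equation:three}
D,\qquad g^{-1}D,\qquad\{c(g,x)=c(g,x')\}
\end{equation}
imply the third.

Put $\theta:=\EE[\one_D\mid\cA]$ and $f:=\one_D-\theta$. As $\theta$ is the probability that two independent samples from a measure on $H$ agree, $\theta\geq1/|H|$. Let $\nu_g$ be the conditional law of $(b,b_g)$ given $\cA$, and let $\nu_g^0$ be the product of its marginals. The conditional covariance of $\one_D$ and $\one_{g^{-1}D}$ is the difference between the probabilities of one event under $\nu_g\otimes\nu_g$ and under $\nu_g^0\otimes\nu_g^0$. Its absolute value is therefore at most twice the total variation distance between $\nu_g$ and $\nu_g^0$. The inequalities of Jensen and Pinsker give
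$$\langle f_g,f\rangle^2\leq2I(b;b_g\mid\cA).$$
So Lemma \ref{lemma:poincare} applies to $f$. Since $f$ is the image of $\one_D$ under an equivariant orthogonal projection,
$$\frac{1-\lambda_\cA(D)}{|H|}\leq\EE[\theta(1-\theta)]=\|f\|^2\leq\sum_s m(s)\lambda_\cA(D\,\triangle\,s^{-1}D)\leq\sum_s m(s)(1-p_\cA(s)).$$
Finally, $1-p_\cA(g)\leq1-\lambda_\cA(D\cap g^{-1}D)\leq2(1-\lambda_\cA(D))$.
\end{proof}

\paragraph{Resampling a Bernoulli shift.} Now let $c$ be a cocycle over $X=K^G$. Let $x,y\in X$ and $r\in[0,1]^G$ be independent, with the $r_g$ independent and uniform. For $t\in[0,1]$, define $x^t\in X$ by
$$x^t_g:=\begin{cases}y_g&\text{if }r_g\leq t,\\ x_g&\text{otherwise.}\end{cases}$$
Then $x^0=x$ and $x^1=y$, and $(x^t,x^{t'})$ has the law of $(x^0,x^{t'-t})$ when $t\leq t'$. Approximating by functions of finitely many coordinates, we see that every observable $f$ on $X$ satisfies
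\begin{equation}
\label{equation:continuity}
\PP\{f(x^0)\neq f(x^t)\}\to0\qquad\text{as }t\to0.
\end{equation}
Put
$$\tau_t(g):=\PP\{c(g,x^0)=c(g,x^t)\},\qquad\delta(t):=\sum_s m(s)(1-\tau_t(s)).$$
By (\ref{equation:continuity}), $\delta(t)\to0$ as $t\to0$. The following criterion is Popa's malleability argument \cite{popa1}; see also \cite{furman}. We give the proof in the form we need.

\begin{lemma}
\label{lemma:popa}
Let $H$ be any countable group. If $\inf_g\tau_{1/N}(g)>1/2$ for some integer $N\geq1$, then $c$ is cohomologous to a homomorphism.
\end{lemma}

\begin{proof}
Put $t:=1/N$. The law $\lambda$ of $(x^0,x^t)$ is a product measure on $(K\times K)^G$, so it is ergodic. Let $G$ act unitarily on $L^2(\lambda;\ell^2(H))$ by
$$(g\xi)(gx,gx')\big(c(g,x')\,h\,c(g,x)^{-1}\big):=\xi(x,x')(h).$$
Let $\xi_0$ be constantly equal to the indicator of $1_H$, so that $\langle g\xi_0,\xi_0\rangle=\tau_t(g)$. The vector $\xi$ of least norm in the closed convex hull of $G\xi_0$ is invariant, and $\langle\xi,\xi_0\rangle>1/2$. Each $\xi(x,x')$ is nonnegative with sum at most one. The set on which $\xi(x,x')$ has an entry greater than $1/2$ is invariant and of positive measure, hence conull. The position $k(x,x')$ of this entry is unique, and it satisfies
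$$k(gx,gx')=c(g,x')k(x,x')c(g,x)^{-1}.$$

Write $w:=(y,r)$, and set $\ell(x,w):=k(x^{(N-1)t},x^{Nt})\cdots k(x^0,x^t)$. Then
$$\ell(gx,gw)=c(g,y)\ell(x,w)c(g,x)^{-1}.$$
Now take $x,x',w,w'$ independent. The function $n(x,x',w):=\ell(x',w)^{-1}\ell(x,w)$ satisfies
\begin{equation}
\label{equation:n}
n(gx,gx',gw)=c(g,x')n(x,x',w)c(g,x)^{-1}.
\end{equation}
So the event $n(x,x',w)=n(x,x',w')$ is invariant. It has positive measure since $H$ is countable, and it is conull since Bernoulli shifts are ergodic. Fixing a typical $w'$ and putting $b(x):=\ell(x,w')^{-1}$, we obtain $n(x,x',w)=b(x')b(x)^{-1}$ almost everywhere. Now (\ref{equation:n}) reads
$$b(gx)^{-1}c(g,x)b(x)=b(gx')^{-1}c(g,x')b(x').$$
As $x$ and $x'$ are independent, both sides equal a constant $\phi(g)$. The cocycle identity shows that $\phi$ is a homomorphism.
\end{proof}

\section{Proof of the main theorems.}
\label{section:main}

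\paragraph{Descending to a small factor.} We begin with a more precise form of Theorem \ref{theorem:smallintro}. The point of the proof is that the set $U$ is chosen once, before any finite quotient of $H$ is considered.

\begin{proposition}
\label{proposition:legible}
Suppose that $G$ has fixed price one and acts freely and ergodically on $(X,\mu)$. Let $H$ be residually finite, let $c:G\times X\to H$ be a cocycle, and let $\epsilon>0$. Then there are an observable $\alpha$ with $\Ent(\alpha)<\epsilon$ and a set $U\in\gen{\alpha}$ of positive measure such that $c$ is $\gen{\alpha}$-legible on $U$. Moreover, $U$ may be taken inside any given set $X_0$ of positive measure.
\end{proposition}

\begin{proof}
Take $A$ and $U$ from Lemma \ref{lemma:sparse}. Let $\alpha^0$ be blank outside $U$. At $x\in U$, let it record, for each $s\in S$, either the value $c(s,x)\in A$ or the fact that $c(s,x)\notin A$. It has at most $(|A|+1)^{|S|}$ nonblank values. Since $A$ does not depend on $U$, we may take $\mu(U)$ so small that $\Ent(\alpha^0)<\epsilon/4$. By Lemma \ref{lemma:free}, choose $\gamma$ generating a free factor with $\Ent(\gamma)<\epsilon/4$.

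The factor $\cF:=\gen{\alpha^0,\gamma}$ is free and ergodic, so it has cost one. The graph $\Gamma_A(U)$ and the values of $c$ on its edges are $\cF$-measurable. Write $x\sim x'$ when $x$ and $x'$ lie in the same component of this graph. Multiplying along paths, we see that
\begin{equation}
\label{equation:components}
\{x\in U:gx\sim x,\ c(g,x)=h\}\in\cF\qquad\text{for all }g\in G,\ h\in H.
\end{equation}

Let $\rho_k:H\to Q_k$, for $k\geq1$, be homomorphisms to finite groups which together separate the points of $H$. Choose $\eta_k\in(0,1/4)$ such that $\sum_k\mathsf{e}(2\eta_k,|Q_k|)<\epsilon/4$. Because $\cF$ is free, the components of $\Gamma_A(U)$ remain infinite in the factor. Hence there is a set $B_k\subseteq U$ in $\cF$ which meets every component and has $0<\mu(B_k)\leq\eta_k$. For example, take a maximal set with pairwise distances greater than $2j$, where $j>1/\eta_k$. Lemma \ref{lemma:coding} gives an observable $\alpha^k$ with $\Ent(\alpha^k)\leq\mathsf{e}(2\eta_k,|Q_k|)$ such that $\rho_k\circ c$ is $(\cF\vee\gen{\alpha^k})$-legible on $B_k$. Put
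$$\alpha:=(\gamma,\alpha^0,\alpha^1,\alpha^2,\ldots),$$
so that $\Ent(\alpha)<3\epsilon/4$.

Fix $k$. For $x\in U$, let $a(x)$ be the first element of $G$ such that $a(x)x\in B_k$ and $a(x)x\sim x$. By (\ref{equation:components}), both $a(x)$ and $c(a(x),x)$ are $\cF$-measurable. For $x\in U\cap g^{-1}U$,
$$c(g,x)=c(a(gx),gx)^{-1}\cdot c\big(a(gx)\,g\,a(x)^{-1},\,a(x)x\big)\cdot c(a(x),x).$$
The middle term is the value of $c$ between two points of $B_k$. Therefore $\rho_k\circ c$ is $\gen{\alpha}$-legible on all of $U$. Since $c(g,x)=h$ exactly when $\rho_k(c(g,x))=\rho_k(h)$ for every $k$, the cocycle $c$ itself is $\gen{\alpha}$-legible on $U$.

For the last assertion, ergodicity gives $g_0\in G$, $h_0\in H$ and a set $U_0\subseteq U$ of positive measure such that $g_0U_0\subseteq X_0$ and $c(g_0,\cdot)=h_0$ on $U_0$. Shrink $U_0$ until $\Ent(\one_{U_0})<\epsilon/4$, and adjoin $\one_{U_0}$ to $\alpha$. When $x$ and $g_0^{-1}gg_0x$ lie in $U_0$, we have
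$$c(g,g_0x)=h_0\,c(g_0^{-1}gg_0,x)\,h_0^{-1}.$$
So $c$ is $\gen{\alpha}$-legible on $g_0U_0$, and we may replace $U$ by this set.
\end{proof}

\begin{theorem}
\label{theorem:small}
Under the hypotheses of Proposition \ref{proposition:legible}, $c$ is cohomologous to an $\gen{\alpha}$-measurable cocycle for some observable $\alpha$ with $\Ent(\alpha)<\epsilon$.
\end{theorem}

\begin{proof}
By ergodicity, the set $U$ of Proposition \ref{proposition:legible} meets almost every orbit. Apply Lemma \ref{lemma:transfer}.
\end{proof}

\paragraph{Invariance of entropy.} Let $G$ and $H$ act freely and ergodically on $(X,\mu)$ and $(Y,\nu)$. A \emph{stable orbit equivalence of compression $\kappa$} is a measurable bijection $\Theta:X_0\to Y_0$ between sets of positive measure such that $\Theta(Gx\cap X_0)=H\Theta(x)\cap Y_0$ for $x\in X_0$, and $\mu(D)=\kappa\,\nu(\Theta D)$ for measurable $D\subseteq X_0$. An \emph{orbit equivalence} is the case $X_0=X$, $Y_0=Y$.

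We will need the following consequence of Seward's relative generator theorem \cite{sewardkrieger}. Let $\cF$ be a factor of a free ergodic action, and let $\beta$ be an observable such that $\cF\vee\gen{\beta}$ is the full $\sigma$-algebra. Then, for any $\epsilon>0$, there is an observable $\beta'$ with the same property and with $\Ent(\beta')\leq\Ent(\beta\mid\cF)+\epsilon$. In particular,
\begin{equation}
\label{equation:seward}
\Rok(G,X)\leq\Ent(\alpha)+\Ent(\beta\mid\gen{\alpha})\qquad\text{whenever }(\alpha,\beta)\text{ generates.}
\end{equation}

The next theorem, applied in both directions, gives Theorem \ref{theorem:entropyintro}. Once Proposition \ref{proposition:legible} is available, the argument follows the principle of Rudolph and Weiss \cite{rw}.

\begin{theorem}
\label{theorem:entropy}
Suppose that $G$ is nonamenable of fixed price one and that $H$ is residually finite. If $\Theta$ is a stable orbit equivalence of compression $\kappa$ as above, then
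$$\Rok(G,X)\leq\kappa\,\Rok(H,Y).$$
\end{theorem}

\begin{proof}
Choose a measurable $a:X\to G$ with $a(x)x\in X_0$ and $a=1_G$ on $X_0$. Extend $\Theta$ to $X$ by $\Theta(x):=\Theta(a(x)x)$. By freeness, the equation $\Theta(gx)=c(g,x)\Theta(x)$ defines a cocycle $c:G\times X\to H$. Given $\epsilon>0$, take $\alpha$ and $U\subseteq X_0$ from Proposition \ref{proposition:legible}.

Enumerate $H=\{h_0,h_1,\ldots\}$, and put
$$U_i:=\{x\in U:h_i\Theta(x)\notin h_j\Theta(U)\text{ for all }j<i\}.$$
The sets $W_i:=h_i\Theta(U_i)$ partition $Y$, and $\mu(U_i)=\kappa\,\nu(W_i)$. For $x\in U$, we have $h_i\Theta(x)\in h_j\Theta(U)$ if and only if some $g\in G$ satisfies $gx\in U$ and $c(g,x)=h_j^{-1}h_i$. Legibility therefore shows that $U_i\in\gen{\alpha}$.

Let $\beta$ be a generating observable for the action of $H$ on $Y$. Define $\beta^i(x):=\beta(h_i\Theta(x))$ for $x\in U_i$, and $\beta^i:=*$ elsewhere. Since $\sum_i\mu(U_i)<\infty$, almost every point has only finitely many nonblank values, so $\beta^*:=(\beta^i)_i$ is an observable. Moreover,
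$$\Ent(\beta^*\mid\gen{\alpha})\leq\sum_i\Ent(\beta^i\mid\one_{U_i})=\kappa\Ent\big(\beta\mid\{W_i\}_i\big)\leq\kappa\Ent(\beta).$$

We claim that $(\alpha,\beta^*)$ generates. Fix $h\in H$. For $x\in U$, the point $h\Theta(x)$ lies in exactly one $W_i$. So there is exactly one pair $(i,g)$ with $gx\in U_i$ and $c(g,x)=h_i^{-1}h$. This pair depends $\gen{\alpha}$-measurably on $x$, and
$$\beta(h\Theta(x))=\beta(h_i\Theta(gx))=\beta^i(gx).$$
Since $\beta$ generates and $\Theta$ is injective on $U$, every measurable subset of $U$ belongs to $\gen{\alpha,\beta^*}$. The translates of $U$ cover $X$, which proves the claim.

By (\ref{equation:seward}), $\Rok(G,X)\leq\epsilon+\kappa\Ent(\beta)$. Take the infimum over $\epsilon$ and $\beta$.
\end{proof}

\paragraph{Superrigidity of Bernoulli shifts.} We first treat finite targets.

\begin{proposition}
\label{proposition:finite}
If $G$ is sofically cheap and $H$ is finite, then every cocycle $c:G\times K^G\to H$ is cohomologous to a homomorphism.
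\end{proposition}

\begin{proof}
Recall $x^t$, $\tau_t$ and $\delta$ from \S\ref{section:cocycles}. Since $\delta(t)\to0$, by Lemma \ref{lemma:popa} it is enough to show that
\begin{equation}
\label{equation:goal}
1-\tau_t(g)\leq2|H|\,\delta(t)\qquad\text{for all }g\in G,\ t\in[0,1].
\end{equation}
Fix $g$ and $t$, and let $\epsilon>0$. Choose $\eta\in(0,1/4)$ with $\mathsf{e}(2\eta,|H|)<\epsilon/2$, and a free ergodic sofic action $Z$ of cost less than $1+\eta$. Let $\Omega_0$ be the product space with coordinates $(z,x,r,y)$, where $z\in Z$. Regard $c(\,\cdot\,,x^t)$ as a cocycle $\tilde c$ over $\Omega_0$.

Apply Lemma \ref{lemma:coding} to the factor $Z$, and then Lemma \ref{lemma:transfer}. We obtain a finite-valued $\alpha$ with $\Ent(\alpha)<\epsilon/2$, and a transfer function $b$ making $\tilde c$ cohomologous to a cocycle which is measurable with respect to the factor generated by $z$ and $\alpha$.

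Next adjoin a coordinate $u\in[0,1]^G$, and apply Lemma \ref{lemma:pinning} to $b$ and to the factor generated by $z,x,r$ and $\alpha$. By (\ref{equation:sparse}), we can choose $p$ satisfying the conclusion of that lemma with $\Ent(\pi^p)<\epsilon/2$. Let $\cE$ be the factor generated by $z,x,r,u$, and put $\cA:=\cE\vee\gen{\alpha,\pi^p}$. Then $\tilde c$ and $\cA$ satisfy the hypotheses of Lemma \ref{lemma:uniform}.

Under $\lambda_\cE$, the two copies of $x^t$ agree at the coordinates where $r>t$ and are independent elsewhere. Their joint law is thus that of $(x^0,x^t)$, and so $p_\cE=\tau_t$. Since $p_\cA\geq p_\cE$, Lemma \ref{lemma:uniform} gives
\begin{equation}
\label{equation:almost}
1-p_\cA(g)\leq2|H|\,\delta(t).
\end{equation}

It remains to check that $p_\cA(g)\to\tau_t(g)$ as $\epsilon\to0$, even though $Z$ and $\cA$ vary with $\epsilon$. By (\ref{equation:collision}), it suffices to show that every fixed square integrable function $f(x,r,y)$ satisfies
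$$\big\|\EE[f\mid\cA]-\EE[f\mid\cE]\big\|_2\to0.$$
By linearity and density, we may assume that $f=f'(x,r)\one_D$, where $|f'|\leq1$ and $D$ is an event determined by $\beta_F$, for some finite $F\subseteq G$ and some finite-valued function $\beta$ of $y_{1_G}$. Pinsker's inequality and Lemma \ref{lemma:sofic}, with $(x,r,u)$ as the $L^G$ coordinate, yield
$$\big\|\EE[f\mid\cA]-\EE[f\mid\cE]\big\|_2^2\leq\big\|\EE[\one_D\mid\cA]-\PP(D)\big\|_2^2\leq\tfrac12I(\beta_F;\cA)\leq\tfrac12|F|\epsilon.$$
Hence (\ref{equation:goal}) follows from (\ref{equation:almost}).
\end{proof}

The bound (\ref{equation:goal}) depends on $|H|$. Once the cocycle is known to be cohomologous to a homomorphism, this dependence can be removed, and that is how we reach infinite targets.

\begin{theorem}
\label{theorem:bernoulli}
If $G$ is nonamenable and sofically cheap, and $H$ is residually finite, then every cocycle $c:G\times K^G\to H$ is cohomologous to a homomorphism. The groups listed in Theorem \ref{theorem:bernoulliintro} are sofically cheap.
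\end{theorem}

\begin{proof}
Define $\tau_t$ and $\delta$ using $c$, and choose $N$ such that $\delta(t)\leq1/10$ for all $t\leq1/N$. Let $\rho$ be a homomorphism from $H$ to a finite group. By Proposition \ref{proposition:finite}, $\rho\circ c$ is cohomologous to a homomorphism, with some transfer function $b$. Put
$$D_t:=\{b(x^0)=b(x^t)\},\qquad a(t):=\PP(D_t).$$
We have $a(0)=1$, and $a$ is continuous by (\ref{equation:continuity}). As in (\ref{equation:three}), any two of the events
$$D_t,\qquad g^{-1}D_t,\qquad\{\rho(c(g,x^0))=\rho(c(g,x^t))\}$$
imply the third. The space of triples $(x,y,r)$ is a Bernoulli shift, so Lemma \ref{lemma:poincare} gives, for $t\leq1/N$,
$$a(t)(1-a(t))\leq\sum_s m(s)\PP(D_t\,\triangle\,s^{-1}D_t)\leq\delta(t)\leq1/10.$$
Thus $a$ never equals $1/2$ on $[0,1/N]$. By continuity it stays above $1/2$, and the same inequality then gives $1-a(1/N)\leq1/5$. It follows that
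$$\PP\{\rho(c(g,x^0))=\rho(c(g,x^{1/N}))\}\geq3/5\qquad\text{for all }g\in G.$$
Let the kernel of $\rho$ decrease to the trivial subgroup. As $N$ does not depend on $\rho$, we obtain $\tau_{1/N}(g)\geq3/5$ for all $g$. Lemma \ref{lemma:popa} proves the first assertion.

We turn to the list. In case (a), use the Bernoulli shift $[0,1]^G$.

In case (b), given $\eta>0$, choose $G_0$ with $d(G_0)<\eta[G:G_0]$. Inside $G_0$, choose a chain $(G_n)_{n\geq1}$ of finite index normal subgroups of $G$ with trivial intersection. The action on $\varprojlim G/G_n$ is free, ergodic and sofic. By Ab\'ert and Nikolov \cite{an}, its cost is
$$1+\lim_n\frac{d(G_n)-1}{[G:G_n]},$$
which is less than $1+\eta$ by the Schreier index formula.

In case (c), Kielak's theorem \cite{kielak} says that $G$ has a finite index subgroup $M\rtimes\ZZ$ with $M$ finitely generated. The subgroups $M\rtimes n\ZZ$ have boundedly many generators, and virtually RFRS groups are residually finite. So (b) applies.
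\end{proof}

Popa's passage from cocycles to orbit equivalences \cite{popa1} now gives the following.

\begin{corollary}
\label{corollary:oe}
Let $G$ be nonamenable and sofically cheap, with no nontrivial finite normal subgroup. If a nontrivial Bernoulli shift of $G$ is orbit equivalent to a free action of a residually finite group $H$, then the two actions are conjugate via an isomorphism $G\to H$.
\end{corollary}

\begin{proof}
Let $\Theta:X\to Y$ be the orbit equivalence, and write its cocycle as $b(gx)\phi(g)b(x)^{-1}$. The map $\Theta'(x):=b(x)^{-1}\Theta(x)$ satisfies $\Theta'(gx)=\phi(g)\Theta'(x)$, and it sends distinct $G$-orbits into distinct $H$-orbits. By freeness, its fibers are the orbits of $\ker\phi$. The orbits of a free measure preserving action of an infinite group cannot be the fibers of a measurable map to a standard space. So $\ker\phi$ is finite, hence trivial.

Thus $\Theta'$ is injective. It preserves measure on each level set of $b$, so it is an isomorphism of probability spaces. It must then map each $G$-orbit onto an $H$-orbit, and so $\phi$ is surjective.
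\end{proof}

\end{document}
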